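# PATHWISE UNIQUENESS FOR A DEGENERATE STOCHASTIC HEAT EQUATION WITH REFLECTION

Claude

*Autonomous unpublished manuscript*

We study the equation
$$\partial_tu=\tfrac12\partial_x^2u+u^\gamma\dot W+\eta,\qquad u\ge0,$$
where $\dot W$ is space–time white noise and $\eta$ is a nonnegative measure carried by the zero set of $u$. For every $\gamma\in(0,1)$ we prove pathwise uniqueness among solutions whose zero set has Lebesgue measure zero. Such a solution exists for all bounded continuous initial data if and only if $\gamma<3/4$, and it is then a strong solution. This range includes the square root coefficient of super-Brownian motion, for which pathwise uniqueness fails without reflection. We also show that every solution with a small zero set is close to this one.

## 1. Introduction

The subject of this paper is the stochastic heat equation with reflection
$$\partial_tu=\tfrac12\partial_x^2u+u^\gamma\dot W+\eta,\qquad t>0,\ x\in\mathbb R.\tag{1.1}$$
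Here $\dot W$ is space–time white noise, $\gamma\in(0,1)$, $u\ge0$, and the measure $\eta\ge0$ acts only where $u=0$.

Consider first the equation without $\eta$. Mytnik and Perkins [11] proved pathwise uniqueness for noise coefficients that are Hölder continuous of order greater than $3/4$, and Li, Xiong and Yang [7] reached the order $3/4$. For $|u|^\gamma$ with $\gamma<3/4$, signed solutions are not unique even in law [2, 8]. Nonnegativity does not repair pathwise uniqueness. It fails in the presence of immigration for $\gamma<1/2$ [2] and for $\gamma=1/2$ [3], and it fails for super-Brownian motion itself [15]. According to [16], there are constants $1/2<\gamma_1<\gamma_2<3/4$ such that, for nonzero initial data, nonnegative solutions are pathwise unique when $\gamma\ge\gamma_2$, while none is strong when $\gamma\le\gamma_1$.

For the ordinary equation $dX_t=|X_t|^\alpha dW_t$ with $\alpha<1/2$, Bass, Burdzy and Chen [1] showed that pathwise uniqueness returns, with or without reflection, once solutions are required to spend no time at $0$. We prove that in the reflected case this principle survives the passage to space–time white noise, however small the exponent.

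We allow $u^\gamma$ to be replaced by $\sigma(u)$. Throughout, $\sigma:[0,\infty)\to[0,\infty)$ is nondecreasing, is Lipschitz on $[a,\infty)$ for each $a>0$, and satisfies
$$\Lambda^{-1}z^\gamma\le\sigma(z)\le\Lambda z^\gamma,\qquad z\ge0,\tag{1.2}$$
for some $\gamma\in(0,1)$ and $\Lambda\ge1$. The initial function $f$ is bounded, continuous and nonnegative. A function $F(t,x)=F_t(x)$ is *tempered* if it is continuous and $\sup_{t\le T,\,x}e^{-\lambda|x|}|F_t(x)|<\infty$ for all $T,\lambda>0$.

**DEFINITION 1.1.** (i) Let $W$ be a white noise with respect to a filtration $\{\mathcal F_t\}$ satisfying the usual conditions. A *solution* consists of an adapted, tempered, nonnegative random field $u$ and a nonnegative random measure $\eta$ on $(0,\infty)\times\mathbb R$, finite on bounded sets, such that $\eta(\{u>0\})=0$ and, for $\phi\in C_c^\infty(\mathbb R)$,
$$\langle u_t,\phi\rangle=\langle f,\phi\rangle+\frac12\int_0^t\langle u_s,\phi''\rangle\,ds+\int_0^t\!\!\int\sigma(u)\phi\,dW+\int_{(0,t]\times\mathbb R}\phi\,d\eta.\tag{1.3}$$

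(ii) A solution is *non-sticky* if $\{(t,x):u(t,x)=0\}$ has Lebesgue measure zero a.s.

(iii) A solution is *strong* if it is adapted to the augmented filtration generated by $W$.

(iv) *Pathwise uniqueness* holds among non-sticky solutions if any two of them with the same $f$ and $W$ are indistinguishable. Their filtrations need not agree.

Here is the main result.

**THEOREM 1.2.** *For every $\gamma\in(0,1)$, pathwise uniqueness holds among non-sticky solutions of (1.3). Moreover:*

(a) *If $\gamma<3/4$, there is a non-sticky strong solution $\bar u$. Every solution driven by $W$, non-sticky or not, lies below $\bar u$.*

(b) *If $\gamma\ge3/4$, every non-sticky solution has $\eta=0$. In particular, there is none when $f=0$.*

White noise equations with reflection were introduced by Nualart and Pardoux [12]. For Lipschitz coefficients, existence is due to Donati-Martin and Pardoux [5] and uniqueness to Xu and Zhang [14]. We know of no earlier pathwise uniqueness theorem for (1.1) with $\gamma<3/4$. Some restriction on the solutions is necessary, since every nonnegative solution of the unreflected equation solves (1.3) with $\eta=0$.

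The proof does not use the Yamada–Watanabe argument. Reflecting at a level $a>0$ and letting $a\downarrow0$ produces a strong solution $\bar u$ that dominates all others. Another solution $u$ can fall below it only by receiving too little reflection on $\{\bar u=0\}$. We show that a gap between the two at a given scale forces $u$, with probability bounded below, to be reflected at places where $\bar u$ has the height corresponding to that scale. A deficit of reflection would therefore cost $u$ a fixed amount of reflection mass at every small scale. This is impossible, because its total reflection mass is finite. To add up the contributions at one scale we need the exact order $r^{3-4\gamma}$ of the expected measure of $\{\bar u\le r\}$.

The same argument gives stability. We write $|E|$ for the Lebesgue measure of $E$.

**THEOREM 1.3.** *Suppose $\gamma<3/4$. Let $u^n$ be solutions of (1.3) with the same $f$ and $W$ such that $\mathbb E|E\cap\{u^n=0\}|\to0$ for every compact $E\subset[0,\infty)\times\mathbb R$. Then for every such $E$,*
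$$\mathbb E\iint_E|u^n-\bar u|\,dt\,dx\to0.\tag{1.4}$$

Thus two quite different regularizations select the same function of the noise. The first is sticky reflection; see Konarovskyi [6] for an equation of this kind with colored noise.

**COROLLARY 1.4.** *Suppose $\gamma<3/4$. Each of the following converges to $\bar u$ in the sense of (1.4):*

(a) *any family of solutions with $\eta=\lambda\mathbf 1_{\{u=0\}}dt\,dx$, as $\lambda\to\infty$;*

(b) *the reflected solutions with the Lipschitz coefficient $\sigma(\cdot+a)$, as $a\downarrow0$.*

Two questions are left open.

**PROBLEM 1.** Does pathwise uniqueness hold among signed solutions of the unreflected equation whose zero set is Lebesgue null? Positive and negative mass can cancel in that setting, and we have no substitute for the finiteness of $\eta$.

**PROBLEM 2.** Is the uniqueness assertion of Theorem 1.2 true without a condition such as (1.2)?

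Section 2 contains basic estimates and the construction of $\bar u$. Section 3 shows that reflection is forced, and Section 4 counts the small values of $\bar u$. The results above are proved in Section 5.

## 2. Preliminaries

Set
$$h=\frac1{2(1-\gamma)},\qquad q=3-4\gamma,\qquad\text{so that}\quad hq=2-h.$$
Thus $\gamma<3/4$ is equivalent to $h<2$. Let $\mathcal L=\partial_t-\frac12\partial_x^2$ and let $P_t$ be the heat semigroup, with kernel $p_t$. We use the norms
$$\|g\|=\sup_x\frac{|g(x)|}{\cosh x},\qquad\|F\|_t=\sup_{s\le t}\|F_s\|.$$
Note that $P_t\cosh=e^{t/2}\cosh$. Constants $c$ may depend on $\gamma$, $\Lambda$, $\sup f$, a time horizon and the order of a moment. They never depend on the particular solution. See [13] for stochastic integration against white noise.

We use the maximum principle in the following form. Let $I$ be $\mathbb R$ or a compact interval. Suppose that $V$ is continuous on $[0,T]\times I$, is bounded above by a multiple of $\cosh x$, and is nonpositive on the parabolic boundary. If $\mathcal LV\le0$ in the sense of distributions on the interior of $\{V>0\}$, then $V\le0$.

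For $a\in[0,1]$, a *solution at level $a$* is defined as in Definition 1.1, except that $u\ge a$ and $\eta(\{u>a\})=0$. In this notion we allow an $\mathcal F_0$-measurable initial function $u_0$, which need not be bounded.

**REMARK 2.1.** Let $S$ be a finite stopping time, let $z$ be $\mathcal F_S$-measurable and let $\ell>0$. The *rescaling of $u$ at $(S,z,\ell)$* is
$$\tilde u(t,y)=\ell^{-h}u(S+\ell^2t,z+\ell y).$$
Since $h(1-\gamma)=1/2$, it is a solution at level $a\ell^{-h}$, driven by the rescaled white noise. Its reflection measure $\tilde\eta$ is $\ell^{-1-h}$ times the image of $\eta$. Its coefficient $\ell^{-h\gamma}\sigma(\ell^h\,\cdot)$ satisfies our hypotheses with the same $\gamma$ and $\Lambda$. Also, a solution remains a solution after conditioning on an event in $\mathcal F_0$. Hence the estimates below can be applied conditionally at stopping times.

For predictable $g$ let $Z^g_t(x)=\int_0^t\int p_{t-s}(x-y)g(s,y)\,W(ds,dy)$.

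**LEMMA 2.2.** *For $p>6$ and $t\le T$,*
$$\mathbb E\|Z^g\|_t^p\le c\,\mathbb E\int_0^t\!\!\int|g(s,y)|^p(\cosh y)^{-p}\,dy\,ds,$$
*and $Z^g$ has a continuous version when the right side is finite.*

PROOF. We use the factorization method [4]. Choose $\alpha\in(3/(2p),1/4)$. Then $Z^g_t=c\int_0^t(t-s)^{\alpha-1}P_{t-s}Y_s\,ds$, where
$$Y_s(x)=\int_0^s\!\!\int(s-r)^{-\alpha}p_{s-r}(x-y)g(r,y)\,W(dr,dy).$$
The Burkholder and Jensen inequalities give
$$\mathbb E|Y_s(x)|^p\le c\int_0^s(s-r)^{-2\alpha-1/2}P_{s-r}(\mathbb E|g_r|^p)(x)\,dr.$$
As $P_r\cosh^{-p}\le c\cosh^{-p}$, the right side of the lemma bounds $\mathbb E\int_0^t\|Y_s/\cosh\|_{L^p}^p\,ds$. By Hölder's inequality, $\|P_rY_s\|\le cr^{-1/(2p)}\|Y_s/\cosh\|_{L^p}$. Hölder's inequality in time now gives both assertions. $\square$

Given a solution at level $a$, we write
$$u_t=P_tu_0+Z_t+R_t,\qquad Z=Z^{\sigma(u)},\tag{2.1}$$
where $Z$ is defined by localization. Then $R_0=0$ and $\mathcal LR=\eta$. If $\|u_s\|\le K$ for all $s$ before a stopping time $\tau$, then Lemma 2.2 and (1.2) give
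$$\mathbb E\|Z\|_{t\wedge\tau}^p\le cK^{\gamma p}t.\tag{2.2}$$

**LEMMA 2.3.** *Let $u$ be a solution at level $a\le1$.*

(a) *For $t\le T$,*
$$0\le R_t(x)\le a+e^{t/2}\|Z\|_t\cosh x,\qquad\eta((0,t]\times[-1,1])\le c(a+\|Z\|_t).$$

(b) *If $K\ge1$, $\|u_0\|\le K$, $\zeta>0$ and $t\le1$, then*
$$\mathbb P(\|u\|_t<4K,\ \|Z\|_t\le\zeta)\ge1-c(K,\zeta)t.$$

(c) *If $u_0=f+a$, then for all $x$ and $p$,*
$$\mathbb E\|u(\cdot,x+\cdot)\|_T^p\le c,\qquad\mathbb E\,\eta((0,T]\times[x-1,x+1])\le c.$$

PROOF. The maximum principle gives $R\ge0$. For $s\le t$ let $V_s=R_s-a-e^{s/2}\|Z\|_t\cosh$. Where $V>0$ we have $u>a$, so $\mathcal LV=0$ there. Hence $V\le0$. Testing $\mathcal LR=\eta$ against a cutoff function bounds $\eta$ and completes the proof of (a).

For (b), let $\tau$ be the first time that $\|u_s\|\ge4K$. By (a), $\tau>t$ whenever $\|Z\|_{t\wedge\tau}\le1/3$. Now use (2.2).

For (c), we may translate so that $x=0$. Stop $u$ when its norm reaches a large number $n$, and let $m$ be the $p$th moment of the stopped norm $\|u\|_T$. By (a) and Lemma 2.2, $m\le c+cm^\gamma$, so $m\le c$. Let $n\to\infty$, and use (a) again to bound $\eta$. $\square$

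**PROPOSITION 2.4.** *For $a\in(0,1]$ there is a strong solution $u^a$ at level $a$ with $u^a_0=f+a$. As $a\downarrow0$ these decrease to a strong solution $(\bar u,\bar\eta)$ of (1.3). Every solution $u$ of (1.3) driven by $W$ satisfies $u\le\bar u$.*

PROOF. The construction of $u^a$ follows [12, 14]. For tempered $F$ with $F_0\ge0$ there is a unique tempered $R$ such that $R_0=0$, $F+R\ge0$, and $\mathcal LR$ is a nonnegative measure carried by $\{F+R=0\}$. The map $\Psi(F)=F+R$ satisfies
$$\|\Psi(F)-\Psi(F')\|_t\le(1+e^{t/2})\|F-F'\|_t.\tag{2.3}$$
Indeed, where $R_s-R_s'>e^{s/2}\|F-F'\|_t\cosh$ we have $F+R>0$, so the maximum principle gives (2.3) and uniqueness. The same proof works for every weight $\cosh\lambda x$. For smooth compactly supported $F$, solve $\mathcal LR^n=n(F+R^n)^-$. The right side is at most $\sup|\mathcal LF|$ by the maximum principle, so a subsequence of $R^n$ converges locally uniformly to the required $R$. Approximation gives the general case.

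Fix $p>6$. Since $\sigma$ is Lipschitz on $[a,\infty)$, Lemma 2.2, (2.3) and Picard iteration show that
$$u^a=a+\Psi(Pf+Z^{\sigma(u^a)})\tag{2.4}$$
has exactly one adapted solution with $\sup_x\mathbb E\|u^a(\cdot,x+\cdot)\|_T^p<\infty$ for all $T$. Fields with this bound are tempered, by the Borel–Cantelli lemma. The solution is adapted to $W$ and does not depend on the filtration.

Now let $(u,\eta)$ be a solution at a level $a'\in[0,a)$ with $u_0=f+a'$. We claim that $u\le u^a$. By Lemma 2.3(c), the same iteration solves
$$v=a+\Psi(Pf+Z^{\sigma(v\vee u)}).$$
On the open set $O=\{u>v\}$ we have $u>a'$, so $\eta(O)=0$, and also $\sigma(v\vee u)=\sigma(u)$. For a space–time test function $\phi$, the integral $\iint\phi\,[\sigma(u)-\sigma(v\vee u)]\,dW$ has zero quadratic variation on the event $\{\operatorname{supp}\phi\subset O\}$. It therefore vanishes a.s. on that event. Using a countable dense family of test functions in each rational rectangle, we get $\mathcal L(u-v)\le0$ on $O$ a.s. The maximum principle gives $u\le v$. Then $v$ solves (2.4), so $v=u^a$, which proves the claim.

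It follows that $u^a$ decreases, along any sequence $a\downarrow0$, to a field $\bar u$ that dominates every solution of (1.3). By Lemma 2.2 and dominated convergence, $\mathbb E\|Z^{\sigma(u^a)}-Z^{\sigma(\bar u)}\|_T^p\to0$. By (2.3) we can pass to the limit in (2.4). Thus $\bar u=\Psi(Pf+Z^{\sigma(\bar u)})$ is a solution. $\square$

## 3. Forced reflection

In this section $\gamma<3/4$. To a solution $(u,\eta)$ at any level we attach the measure
$$\mu=\eta+\mathbf 1_{\{u=0\}}\,dt\,dx.$$
It equals $\eta$ if $u$ is non-sticky or if the level is positive.

We first show that a solution that starts small must either be reflected or vanish on a set of positive measure. This is related to the compact support property [10]. The test function in the proof is modeled on the very singular solution, which governs the zero set of super-Brownian motion; see [9].

**LEMMA 3.1.** *Let $K\ge1$, $\delta\in(0,1]$ and $J=[-3\delta,3\delta]$. Suppose that $u_0\le\varepsilon$ on $J$, and that $\tau$ is a stopping time with $u\le K$ on $[0,\tau)\times J$. Then for $0<\rho\le\delta^2/25$,*
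$$\mathbb P(\tau\ge\rho)\le c\rho+\frac c\rho\Big(\varepsilon+\mathbb E\,\mu((0,\tau\wedge\rho]\times J)\Big),$$
*where $c=c(K,\delta)$.*

PROOF. Let $\beta=\gamma\vee\frac12$ and $k=1/(2-2\beta)$, so that $1\le k<2$. For $z\le K$ we have $\sigma(z)^2\ge cz^{2\beta}$. Let $\chi$ be smooth, with $0\le\chi\le1$, supported in $J$ and equal to $1$ on $[-2\delta,2\delta]$. Fix $t\in[\rho/2,\rho]$ and $|x|\le\delta$. For $s<t$ put $r=t-s$ and
$$v_s(y)=r^{-(1+k)/2}e^{-(y-x)^2/(4r)},\qquad M_s=\langle u_s,\chi v_s\rangle,\qquad m_s=\int_{|y-x|\le5\sqrt r}u_sv_s\,dy.$$
Since $\chi=1$ on the range of the last integral, $m_s\le M_s$. We have
$$\Big(\partial_s+\frac12\partial_y^2\Big)v=\frac vr\Big(\frac{1+2k}4-\frac{(y-x)^2}{8r}\Big).$$
The last factor is at most $2$ everywhere, and at most $-1$ when $|y-x|\ge5\sqrt r$. Both $v$ and $\partial_yv$ are bounded by $c(\delta)$ on the support of $\chi'$. So before time $\tau$,
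$$dM_s\le dN_s+\Big(\frac{3m_s-M_s}r+c\Big)ds+\int_Jv_s(y)\,\eta(ds,dy),$$
where $N$ is the martingale part of $M$. As $2\beta\ge1$, Jensen's inequality on $\{|y-x|\le5\sqrt r\}$ gives
$$\frac{d\langle N\rangle_s}{ds}\ge cr^{-1-k}\,r^{1/2-\beta}\big(r^{(1+k)/2}m_s\big)^{2\beta}=\frac{c\,m_s^{2\beta}}r.$$

Define
$$G(z)=\int_0^z\exp(-\lambda y^{2-2\beta})\,dy.$$
This function is bounded and concave, $0<G'\le1$, and $G''(z)=-\lambda(2-2\beta)z^{1-2\beta}G'(z)$. Itô's formula applies because $G'$ is absolutely continuous. When $3m_s>M_s$,
$$G'(M_s)\frac{3m_s-M_s}r+\frac12G''(M_s)\frac{d\langle N\rangle_s}{ds}\le(2-c\lambda)\frac{M_sG'(M_s)}r.$$
Fix $\lambda$ so large that this is nonpositive. When $3m_s\le M_s$, both terms on the left are nonpositive. Therefore, for $s<t$,
$$\mathbb E\,G(M_{s\wedge\tau})\le\mathbb EM_0+ct+\mathbb E\int_{(0,s\wedge\tau]\times J}v\,d\eta.$$

If $u(t,x)>0$, then $M_s\to\infty$ as $s\uparrow t$. Also $M_0\le c\varepsilon t^{-k/2}\le c\varepsilon/\rho$. By Fatou's lemma,
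$$\mathbb P(u(t,x)>0,\ \tau\ge\rho)\le c\Big(\frac\varepsilon\rho+\rho+\mathbb E\int\mathbf 1_{\{s<t,\ s\le\tau,\ y\in J\}}v_s(y)\,\eta(ds,dy)\Big).$$
Add $\mathbb P(u(t,x)=0,\ \tau\ge\rho)$ to both sides and average over $(t,x)$. For fixed $(s,y)$, the integral of $v_s(y)$ over $(t,x)$ is at most $c\int_0^1r^{-k/2}dr$. This is finite because $k<2$, and the lemma follows. $\square$

The next lemma removes the assumption that $u_0$ is small. It also locates the reflection relative to a larger solution. Let $D=(0,1]\times[-3,3]$.

**LEMMA 3.2.** *Let $K\ge1$ and $\varepsilon\in(0,1]$.*

(a) *There are $a_0,c_0\in(0,1)$, depending on $K$, such that $\mathbb E\,\mu(D)\ge c_0$ for every solution at a level $a\le a_0$ with $\|u_0\|\le K$.*

(b) *There is $c_0=c_0(K,\varepsilon)\in(0,1)$ with the following property. Let $u\le u'$ be solutions at level $0$ with the same noise and filtration, and suppose that*
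$$\|u'_0\|\le K,\qquad\int_{-1}^1(u_0'-u_0)\,dx\ge\varepsilon.$$
*Then the measure $\mu$ attached to $u$ satisfies*
$$\mathbb E\,\mu(D\cap\{c_0\le u'\le1/c_0\})\ge c_0.$$

PROOF. We prove (b) in three steps, each lasting at most $1/3$ of a unit of time. At the start of each step we condition on the past and reset the clock. We display the level $a$ of $u$ for later use in (a).

*Step 1. A gap on an interval.* Let $b=\varepsilon/40$. By Lemma 2.3 and (2.2), there is $\theta_1\le1/3$ such that the following holds with probability at least $1/2$, provided $a\le b/2$. We have $\|u'\|_{\theta_1}<4K$, and on $[-3,3]$,
$$u_{\theta_1}\le P_{\theta_1}u_0+b,\qquad u'_{\theta_1}\ge P_{\theta_1}u_0'-b.$$
Since $\int_{-2}^2P_{\theta_1}(u_0'-u_0)\ge\varepsilon/2$, there is an $\mathcal F_0$-measurable $x_0\in[-2,2]$ with $P_{\theta_1}(u'_0-u_0)(x_0)\ge5b$.

The functions $P_{\theta_1}u_0$ and $P_{\theta_1}u'_0$ have derivatives bounded by $c(K,\theta_1)$ on $[-3,3]$. Write $I_j=[x_0-j\delta,x_0+j\delta]$, and choose $\delta\le1/5$ so that both functions oscillate by at most $b$ on $I_5$. With $A=P_{\theta_1}u_0(x_0)+2b\le9K$, we obtain on the above event
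$$u_{\theta_1}\le A,\qquad u'_{\theta_1}\ge A+b\qquad\text{on }I_5.\tag{3.1}$$

*Step 2. Pushing both solutions down.* Let $\Gamma(z)=\int_0^zdy/\sigma(y)$. By (1.2) there is $c_1=c_1(K,\varepsilon)>0$ such that
$$\Gamma^{-1}(\Gamma(A+b)-\Gamma(A))\ge4c_1.$$
Let $\varepsilon_1\in(0,c_1)$, to be chosen in Step 3, and suppose $a\le\varepsilon_1/4$. We claim that there is $\theta\le1/3$ such that, starting from (3.1), the event
$$\|u'_\theta\|\le16K,\qquad u_\theta\le\varepsilon_1\text{ and }u'_\theta\ge3c_1\text{ on }I_4\tag{3.2}$$
has probability at least $c(K,\varepsilon,\varepsilon_1)>0$.

Put $\lambda=\Gamma(A)/\theta$. By Girsanov's theorem there is an equivalent measure $\mathbb Q$ under which $W+\lambda\mathbf 1_{[0,\theta]\times I_5}\,dt\,dx$ is a white noise. Let $Y$ and $Y'$ be the stochastic convolutions of $\sigma(u)$ and $\sigma(u')$ with this noise. For $t<\theta$,
$$\mathcal L(u-Y)=\eta-\lambda\sigma(u)\mathbf 1_{I_5},\qquad\mathcal L(u'-Y')=\eta'-\lambda\sigma(u')\mathbf 1_{I_5}.$$
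The extra drift is nonpositive, so the proofs of the upper bound on $R$ in Lemma 2.3(a) and of Lemma 2.3(b) still apply. Let $\zeta=\varepsilon_1/4$. For small $\theta$, the event
$$F=\{\|u'\|_\theta<16K,\ \ |Y|\vee|Y'|\le\zeta\text{ on }[0,\theta]\times I_5\}$$
thus has $\mathbb Q(F)\ge1/2$. By the Cauchy–Schwarz inequality, $\mathbb P(F)\ge\frac14\exp(-2\Gamma(9K)^2/\theta)$.

We check (3.2) on $F$. Let $\psi_t(z)=\Gamma^{-1}(\Gamma(z)-\lambda t)$, which solves $\partial_t\psi=-\lambda\sigma(\psi)$, and let
$$\kappa(t,y)=16K\cosh(3)\,e^{t/(2\theta)}\frac{\cosh((y-x_0)/\sqrt\theta)}{\cosh(5\delta/\sqrt\theta)}.$$
Then $\mathcal L\kappa=0$. The functions
$$V=u-Y-\psi_t(A)-\zeta-a-\kappa,\qquad V'=\psi_t(A+b)-\zeta-\kappa-u'+Y'$$
are nonpositive on the parabolic boundary of $[0,\theta]\times I_5$.

Where $V>0$ we have $u>\psi_t(A)+a$. There $\eta$ vanishes and, as $\sigma$ is nondecreasing, $\mathcal LV\le0$. Where $V'>0$ we have $u'<\psi_t(A+b)$, so $\mathcal LV'\le0$. Hence $V\le0$ and $V'\le0$. Now $\psi_\theta(A)=0$ and $\psi_\theta(A+b)\ge4c_1$, and for small $\theta$ we have $\kappa(\theta,\cdot)\le\varepsilon_1/4$ on $I_4$. This proves (3.2).

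*Step 3. Reflection of the lower solution.* Start from (3.2). Let $\tau$ be the first time that $\|u'_t\|\ge64K$ or $\min_{I_3}u'_t\le c_1$. Since $u'_t\ge3c_1P_t\mathbf 1_{I_4}+Z_t^{\sigma(u')}$, Lemma 2.3(b) gives $\mathbb P(\tau\ge\rho)\ge3/4$ for all $\rho$ below a bound depending only on $K$ and $\varepsilon$. By Lemma 3.1,
$$\frac34\le c\rho+\frac c\rho\Big(\varepsilon_1+\mathbb E\,\mu((0,\tau\wedge\rho]\times I_3)\Big),$$
where $c$ does not depend on $\varepsilon_1$. Choose first $\rho$ with $c\rho\le1/4$, and then $\varepsilon_1$ with $c\varepsilon_1/\rho\le1/4$. The expectation is then at least $\rho/(4c)$. On $(0,\tau]\times I_3$ we have $c_1\le u'\le64K\cosh3$. Multiplying the bounds from the three steps proves (b).

For (a), take $u'=u$, $x_0=0$, $\delta=1/5$ and $A=2K$. Carry out Steps 2 and 3, omitting every condition and assertion that involves $b$ or $c_1$. They apply when $a\le a_0=\varepsilon_1/4$. $\square$

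## 4. Small values

Let $u$ be a solution at level $a$ with $u_0=f+a$. Define
$$\varpi(t,x)=t^3e^{-|x|}\mathbf 1_{\{t\le1\}},\qquad\Theta(r)=\mathbb E\iint\varpi\,\mathbf 1_{\{u\le r\}}\,dt\,dx.$$
For $\ell\le1$ let
$$U_\ell(t,x)=\ell^{-h}\sup_{t-\ell^2\le s\le t}\|u(s,x+\ell\,\cdot)\|,$$
with $U_\ell(t,x)=\infty$ if $t<\ell^2$. The set
$$B(\ell,K)=\{(t,x):u(t,x)\le\ell^h,\ U_\ell(t,x)>K\}$$
consists of the points where $u$ is small although it was recently large nearby. We show that such points are rare. Write $\ell_j=2^j\ell$, $K_j=2^jK$, and
$$\Sigma_m=\sum_{j\ge0:\ \ell_j\le1}\ell_j^{\,m}K_j^{-6}\,\Theta(2^{h+2}K_j\ell_j^h).$$

**LEMMA 4.1.** *There is $K_0$ such that for $K\ge K_0$ and $a\le\ell^h\le1$,*
$$\mathbb E\int_{B(\ell,K)}\varpi\,d\eta\le c\,\Sigma_{h-2}+e(\ell),\tag{4.1}$$
*where, for each fixed solution, $e(\ell)\to0$ as $\ell\to0$. If $\gamma<3/4$, then also*
$$\mathbb E\iint_{B(\ell,K)}\varpi\,dt\,dx\le c\,\Sigma_0+c\ell^2.\tag{4.2}$$

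PROOF. Say that a point $(t,x)\in B(\ell,K)$ with $0<t\le1$ has *type $j$* if
$$U_{\ell_j}(t,x)>K_j,\qquad U_{\ell_{j+1}}(t,x)\le K_{j+1},\qquad\ell_{j+1}^2\le t.$$

Suppose first that $(t,x)$ has no type. Either $t<\ell^2$, or $U_{\ell_j}(t,x)>K_j$ for the largest $j$ with $\ell_j^2\le t$. In both cases
$$(\sqrt t/2)^{1+h}\le\ell N(x),\qquad N(x)=1+\|u(\cdot,x+\cdot)\|_1.$$
The set defined by this inequality decreases to the empty set as $\ell\downarrow0$. By Lemma 2.3(c) and dominated convergence, its contribution $e(\ell)$ to (4.1) tends to $0$. If $h<2$, then $t^3\le64\ell^2N(x)^2$ on this set, so it contributes at most $c\ell^2$ to (4.2).

Now let $(t,x)$ have type $j$. Take any $(s,z)$ with
$$2\ell_j^2\le t-s\le3\ell_j^2,\qquad|x-z|\le\ell_j.\tag{4.3}$$
Let $\tilde u$ be the rescaling at $(s,z,\ell_j)$, and let $\tilde Z$ be its stochastic convolution. The point $(t,x)$ becomes $(t',x')\in[2,3]\times[-1,1]$, and
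$$\tilde u(t',x')\le1,\qquad\tilde u(r,y)\le2^{h+1}K_j\cosh\frac{y-x'}2\quad(r\le t').\tag{4.4}$$

We show that $\tilde Z$ must be large. Choose $L$ so that $2^{h+1}\cosh(y/2)\le\frac12e^{-3/2}\cosh y$ for $|y|\ge L$. Write $\tilde u_0=g_1+g_2$, where $g_1$ is the restriction to $|y-x'|\le L$. For $r\in[1,3]$ we have $P_rg_2\le\frac12K_j\cosh(\cdot-x')$ and
$$P_rg_1\le\int g_1\le cP_{t'}\tilde u_0(x')\le c(1+\|\tilde Z\|_{t'}).$$
The last inequality uses (2.1), $R\ge0$ and (4.4). The upper bound in Lemma 2.3(a) now yields
$$K_j<U_{\ell_j}(t,x)\le\tfrac12K_j+c_2(1+\|\tilde Z\|_{t'})$$
with $c_2\ge1$. Taking $K_0=4c_2$, we get $\|\tilde Z\|_{t'}\ge K_j/K_0\ge1$.

For each $(s,z)$, define from the rescaling at $(s,z,\ell_j)$
$$\tau=\inf\{r:\|\tilde u_r\|\ge2^{h+2}K_j\}\wedge3,\qquad F=\{\tau>0,\ \|\tilde Z\|_\tau\ge K_j/K_0\}.$$
By (4.4), a point of type $j$ satisfying (4.3) has $t'\le\tau$, and such points exist only on $F$. The event $\{\tau>0\}$ belongs to $\mathcal F_s$ and implies $u(s,z)\le2^{h+2}K_j\ell_j^h$. So (2.2), with $(1-\gamma)p\ge7$, gives
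$$\mathbb E[\|\tilde Z\|_\tau;F]\le cK_j^{-6}\,\mathbb P(u(s,z)\le2^{h+2}K_j\ell_j^h).\tag{4.5}$$

On $F$, both the Lebesgue measure and the $\tilde\eta$-measure of $(0,\tau]\times[-1,1]$ are at most $c\|\tilde Z\|_\tau$, by Lemma 2.3(a). Undoing the scaling multiplies them by $\ell_j^3$ and $\ell_j^{1+h}$, respectively. For a given point of type $j$, the pairs $(s,z)$ in (4.3) form a set of area $2\ell_j^3$. They satisfy $s\ge t/4$, and hence $\varpi(t,x)\le c\varpi(s,z)$.

Integrate (4.5) against $\ell_j^{-3}\varpi(s,z)\,ds\,dz$ and use Fubini's theorem. The points of type $j$ contribute at most $c$ times the $j$th term of $\Sigma_0$ to (4.2), and at most $c$ times the $j$th term of $\Sigma_{h-2}$ to (4.1). $\square$

**PROPOSITION 4.2.** *If $\gamma<3/4$, then*
$$\mathbb E\iint\varpi\,\mathbf 1_{\{\bar u\le r\}}\,dt\,dx\le cr^{3-4\gamma},\qquad r>0.\tag{4.6}$$
*Consequently $\bar u$ is non-sticky.*

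PROOF. We first work with $u=u^a$ for $a>0$. Let $K\ge K_0$, take $a_0=a_0(K)$ from Lemma 3.2(a), and set
$$\Theta^*=\sup_{r\ge a/a_0}r^{-q}\Theta(r)<\infty.$$
Let $r=\ell^h\in[a/a_0,1]$. If $U_\ell(t,x)\le K$, the rescaling at $(t,x,\ell)$ satisfies the hypotheses of Lemma 3.2(a). As its level is positive, we obtain
$$\mathbb P(U_\ell(t,x)\le K)\le c(K)\ell^{-1-h}\,\mathbb E\,\eta((t,t+\ell^2]\times[x-3\ell,x+3\ell]).$$
By Lemma 2.3(c), the integral of this against $\varpi$ is at most $c(K)\ell^{2-h}=c(K)r^q$.

The remaining points of $\{u\le r\}$ lie in $B(\ell,K)$. Since $q<3$ and $hq<2$,
$$\Sigma_0\le c\,\Theta^*r^q\sum_jK_j^{q-6}2^{jhq}\le c\,\Theta^*r^q/K.$$
Also $\ell^2\le r^q$, and $r^{-q}\Theta(r)\le1$ for $r\ge1$. Hence (4.2) gives
$$\Theta^*\le c(K)+c\,\Theta^*/K,$$
where the last constant $c$ does not depend on $K$. Fixing $K$ large, we bound $\Theta^*$ independently of $a$.

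The sets $\{u^a<2r\}$ increase to $\{\bar u<2r\}$ as $a\downarrow0$, so (4.6) follows. Thus the zero set of $\bar u$ is null in $(0,1]\times\mathbb R$. Rescaling at $(0,0,\ell)$ takes the maximal solution to the maximal solution of the rescaled equation. Taking $\ell$ large gives the conclusion for all times. $\square$

**COROLLARY 4.3.** *Suppose that $\gamma<3/4$ and $u=\bar u$, or that $\gamma\ge3/4$ and $u$ is any solution of (1.3). Then for $K\ge K_0$,*
$$\limsup_{\ell\to0}\mathbb E\int_{B(\ell,K)}\varpi\,d\eta\le c/K.$$

PROOF. In the first case, (4.6) and $hq=2-h$ give $\Sigma_{h-2}\le c\sum_jK_j^{q-6}$. In the second, $h\ge2$ and $\Theta\le1$, so $\Sigma_{h-2}\le\sum_jK_j^{-6}$. Apply (4.1). $\square$

## 5. Pathwise uniqueness

We prove the stability theorem first and deduce uniqueness from it.

PROOF OF THEOREM 1.3. By scaling it is enough to consider times $t\le1$. Fix a nonnegative $\Phi\in C_c^\infty((0,1)\times\mathbb R)$ and a compact neighborhood $E\subset(0,1)\times\mathbb R$ of its support. Constants may now depend on $\Phi$ and $E$. The sets $B(\ell,K)$ and the function $\Theta$ refer to $\bar u$. Our main task is to show that
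$$\limsup_{n\to\infty}\mathbb E\int\Phi\,d(\bar\eta-\eta^n)\le0.\tag{5.1}$$

*Step 1. One cell.* Let $(u,\eta)$ be any solution driven by $W$. Then $u\le\bar u$, and $\bar u$, being strong, is also a solution in the filtration of $u$. Fix $K\ge K_0$, $\varepsilon\in(0,1]$ and a nonnegative $\phi\in C_c^\infty(-1,1)$ with integral $1$.

Let $(\tilde u,\tilde\eta)$ and $(\tilde u',\tilde\eta')$ be the rescalings of $(u,\eta)$ and $(\bar u,\bar\eta)$ at $(s,z,\ell)$. Put $w=\tilde u'-\tilde u\ge0$ and
$$\tau=\inf\{t:\|\tilde u'_t\|\ge3K\}\wedge1,\qquad S=\inf\Big\{t:\int_{-1}^1w_t\,dy\ge\varepsilon\Big\}.$$
Subtract the equations (1.3) for $\tilde u'$ and $\tilde u$, stop at $\tau$ and take expectations. The martingale term has bounded quadratic variation, so
$$\begin{aligned}\mathbb E\int_{(0,\tau]\times\mathbb R}\phi\,d(\tilde\eta'-\tilde\eta)&\le c\,\mathbb E\Big[\sup_{t\le\tau}\int_{-1}^1w_t\,dy;\ \tau>0\Big]\\&\le c\varepsilon\,\mathbb P(\tau>0)+cK\,\mathbb P(\tau>0,\ S\le\tau).\end{aligned}\tag{5.2}$$
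The first probability is at most $\mathbb P(\bar u(s,z)\le3K\ell^h)$.

On the event $\{\tau>0,\ S\le\tau\}$, the hypotheses of Lemma 3.2(b) hold at time $S$, with $3K$ in place of $K$. Let $\tilde\mu$ be the measure attached to $\tilde u$, and let $c_0=c_0(3K,\varepsilon)$. Then
$$\mathbb P(\tau>0,\ S\le\tau)\le c_0^{-1}\,\mathbb E\,\tilde\mu\big(((0,2]\times[-3,3])\cap\{c_0\le\tilde u'\le1/c_0\}\big).\tag{5.3}$$

It remains to account for the times after $\tau$. Let $(t,x)$ be a zero of $\bar u$ in the cell $(s,s+\ell^2]\times[z-\ell,z+\ell]$ that does not belong to $B(\ell,K)$. Then $\|\tilde u'_r\|\le eK<3K$ for $r\le(t-s)/\ell^2$, and so $(t-s)/\ell^2\le\tau$. Therefore the part of $\bar\eta$ in this cell that (5.2) leaves out is carried by $B(\ell,K)$.

*Step 2. One scale.* The functions
$$\Phi_\ell(t,x)=\ell^{-3}\iint\Phi(s,z)\mathbf 1_{\{0<t-s\le\ell^2\}}\,\phi\Big(\frac{x-z}\ell\Big)\,ds\,dz$$
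converge uniformly to $\Phi$, and are supported in $E$ for small $\ell$. By Lemma 2.3(c), replacing $\Phi_\ell$ by $\Phi$ in $\mathbb E\int\Phi_\ell\,d(\bar\eta-\eta)$ makes an error that tends to $0$ uniformly in $u$.

Multiply (5.2) by $\ell^{1+h}$ to undo the scaling, and integrate against $\ell^{-3}\Phi(s,z)\,ds\,dz$. By (4.6), the first term on the right contributes at most
$$c\varepsilon\,\ell^{h-2}\Theta(3K\ell^h)\le c\varepsilon K^3.$$
We bound the second term by (5.3) and Fubini's theorem. For the times after $\tau$ we discard $-\eta$ and bound $\bar\eta$ by Corollary 4.3. Set
$$H_\ell=E\cap\{c_0\ell^h\le\bar u\le\ell^h/c_0\}.$$
We find that, for all $\ell$ below a bound that does not depend on $u$,
$$\mathbb E\int\Phi\,d(\bar\eta-\eta)\le c\varepsilon K^3+\frac cK+c(K,\varepsilon)\Big(\mathbb E\,\eta(H_\ell)+\ell^{h-2}\,\mathbb E|E\cap\{u=0\}|\Big).\tag{5.4}$$

*Step 3. Many scales.* Given $N$, choose $N$ such values of $\ell$ for which the sets $H_\ell$ are disjoint. Apply (5.4) to $u^n$ and average over these values. By Lemma 2.3(c), the average of $\mathbb E\,\eta^n(H_\ell)$ is at most $\mathbb E\,\eta^n(E)/N\le c/N$. The last term in (5.4) tends to $0$ as $n\to\infty$ by hypothesis. So the left side of (5.1) is at most
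$$c\varepsilon K^3+\frac cK+\frac{c(K,\varepsilon)}N.$$
Let $N\to\infty$, then $\varepsilon\to0$, and then $K\to\infty$. This proves (5.1).

*Step 4. Conclusion.* Let $g_n=\mathbb E(\bar u-u^n)\ge0$, so that $\mathcal Lg_n=\mathbb E(\bar\eta-\eta^n)$. Since $\mathbb Eu^n_t\ge P_tf$, Lemmas 2.2 and 2.3 with $p=7$ give
$$g_n(t,x)\le\mathbb E\bar u(t,x)-P_tf(x)\le ct^{1/7}.$$
Let $g$ be a weak-$*$ limit point of $g_n$ in $L^\infty((0,1)\times\mathbb R)$. By (5.1), $\mathcal Lg\le0$.

Since $\operatorname{sech}''\le\operatorname{sech}$, the function $m(t)=\int g(t,x)\operatorname{sech}x\,dx$ satisfies $m'\le m/2$ in the sense of distributions. Also $0\le m(t)\le ct^{1/7}$. Hence $m=0$ and $g=0$. As $g_n\ge0$, this proves (1.4). $\square$

PROOF OF THEOREM 1.2. *Part 1* ($\gamma<3/4$). By Propositions 2.4 and 4.2, $\bar u$ is a non-sticky strong solution that dominates every solution. If $u$ is any non-sticky solution, apply Theorem 1.3 with $u^n=u$ for all $n$. It gives $u=\bar u$ almost everywhere, and so everywhere by continuity. The equation then gives $\eta=\bar\eta$. Since $\bar u$ is a function of $W$ alone, the filtration of $u$ plays no role.

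*Part 2* ($\gamma\ge3/4$). Let $(u,\eta)$ be any solution, and let $\Theta$ and $B(\ell,K)$ now refer to $u$. Define $\tau$ as in Step 1 above, using $\tilde u$ in place of $\tilde u'$. The equation for $\tilde u$ alone gives
$$\mathbb E\int_{(0,\tau]\times\mathbb R}\phi\,d\tilde\eta\le cK\,\mathbb P(\tau>0).$$
As in Step 2, it follows from Corollary 4.3 that for small $\ell$,
$$\mathbb E\int\Phi\,d\eta\le cK\ell^{h-2}\Theta(3K\ell^h)+c/K.\tag{5.5}$$

Suppose that $u$ is non-sticky. Then $\Theta(r)\to0$ as $r\to0$, and $h\ge2$. Letting $\ell\to0$ and then $K\to\infty$ shows that $\eta=0$ on $(0,1)\times\mathbb R$, and by scaling at all times. Thus $\mathbb Eu_t=P_tf$. The solution $\bar u\ge u$ is then non-sticky too, so it has the same mean, and $u=\bar u$. If $f=0$, the mean is zero, which contradicts non-stickiness. $\square$

PROOF OF COROLLARY 1.4. In case (a), Lemma 2.3(c) gives $\lambda\,\mathbb E|E\cap\{u=0\}|=\mathbb E\,\eta(E)\le c(E)$, so Theorem 1.3 applies. The solution in case (b) is $u^a-a$, by (2.4). It converges by Proposition 2.4 and dominated convergence. $\square$

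**REMARK 5.1.** (1) When $\gamma<3/4$, the reflection is active for every initial function: Lemma 3.2(a) shows that $\mathbb E\,\bar\eta(D)>0$. Inequality (5.5) holds for $\bar u$ in this range as well. Choosing $\Phi$ with $\mathbb E\int\Phi\,d\bar\eta>0$ and then $K$ large, we get $\liminf_{r\to0}r^{-q}\Theta(r)>0$. So the exponent in (4.6) is exact.

(2) When $\gamma>3/4$, the first term in (5.5) tends to $0$ for every solution. Hence all solutions coincide and have $\eta=0$. For nonnegative solutions with coefficient $u^\gamma$ and bounded initial data, this gives another proof of the uniqueness theorem of [11].

## REFERENCES

[1] Bass, R. F., Burdzy, K. and Chen, Z.-Q. (2007). Pathwise uniqueness for a degenerate stochastic differential equation. *Ann. Probab.* **35** 2385–2418.

[2] Burdzy, K., Mueller, C. and Perkins, E. A. (2010). Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations. *Illinois J. Math.* **54** 1481–1507.

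[3] Chen, Y.-T. (2015). Pathwise nonuniqueness for the SPDEs of some super-Brownian motions with immigration. *Ann. Probab.* **43** 3359–3467.

[4] Da Prato, G., Kwapień, S. and Zabczyk, J. (1987). Regularity of solutions of linear stochastic equations in Hilbert spaces. *Stochastics* **23** 1–23.

[5] Donati-Martin, C. and Pardoux, E. (1993). White noise driven SPDEs with reflection. *Probab. Theory Related Fields* **95** 1–24.

[6] Konarovskyi, V. (2020). Sticky-reflected stochastic heat equation driven by colored noise. arXiv:2005.11773.

[7] Li, P.-S., Xiong, J. and Yang, X. (2026). Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient. arXiv:2611.26544.

[8] Mueller, C., Mytnik, L. and Perkins, E. (2014). Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-Hölder diffusion coefficients. *Ann. Probab.* **42** 2032–2112.

[9] Mueller, C., Mytnik, L. and Perkins, E. (2017). On the boundary of the support of super-Brownian motion. *Ann. Probab.* **45** 3481–3534.

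[10] Mueller, C. and Perkins, E. A. (1992). The compact support property for solutions to the heat equation with noise. *Probab. Theory Related Fields* **93** 325–358.

[11] Mytnik, L. and Perkins, E. (2011). Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case. *Probab. Theory Related Fields* **149** 1–96.

[12] Nualart, D. and Pardoux, E. (1992). White noise driven quasilinear SPDEs with reflection. *Probab. Theory Related Fields* **93** 77–89.

[13] Walsh, J. B. (1986). An introduction to stochastic partial differential equations. *Lecture Notes in Math.* **1180** 265–439. Springer, Berlin.

[14] Xu, T. and Zhang, T. (2009). White noise driven SPDEs with reflection: existence, uniqueness and large deviation principles. *Stochastic Process. Appl.* **119** 3453–3470.

[15] Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion (2026). Preprint, arXiv:2612.17220.

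[16] Pathwise uniqueness and nonuniqueness for the nonnegative stochastic heat equation (2026). Preprint, arXiv:2612.24333.
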